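\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemme}[thm]{Lemma}

\def\R{\mathbb{R}}
\def\Hyp{\mathbb{H}^2}
\def\F{\mathcal F}
\def\al{\alpha}
\def\ga{\gamma}
\def\de{\delta}
\def\la{\lambda}
\def\La{\Lambda}
\def\si{\sigma}
\def\Si{\Sigma}
\def\ep{\varepsilon}
\def\vp{\varphi}

\begin{document}

\title{Smoothing of surface group actions on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a closed oriented surface of genus at least 2, we prove that every minimal action of the fundamental group by orientation preserving homeomorphisms of the circle is a uniform limit of $C^\infty$ actions. Moreover, a minimal action is locally rigid only if it is geometric. Things are different with an exceptional minimal set: in every genus, we build an action which is not a limit of $C^2$ actions and which is locally rigid without being rigid. This answers a question of Mann and Wolff.
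\end{abstract}

\maketitle

\section{Introduction}

Let $\Si$ be a closed oriented surface of genus $g\geq 2$ and $\pi$ be its fundamental group. By an {\it action} we mean a homomorphism $\rho:\pi\to{\rm Homeo}_+(S^1)$. Actions converge when their values on a finite generating set converge uniformly. We fix a hyperbolic metric on $\Si$, so that $\pi$ also acts on $\Hyp$ and on its circle at infinity $\partial\Hyp$. The quotient of $\Hyp\times S^1$ by the diagonal action is a circle bundle $M_\rho\to\Si$, with a foliation $\F_\rho$ transverse to the fibers. The leaf of $x\in S^1$ is the quotient of $\Hyp$ by the stabilizer of $x$. The action is {\it minimal} when all orbits are dense, and {\it smooth} when it takes its values in the $C^\infty$ diffeomorphisms.

Each generator can be approximated by a diffeomorphism, but this destroys the defining relation of $\pi$. The {\it smoothing problem} is to restore the relation. It is not always possible. By \'E. Ghys \cite{ghys93}, a smooth action of maximal Euler number is conjugate to a Fuchsian one. So, if a Fuchsian action is blown up in such a way that some element gets two attracting fixed points, the result is not a limit of smooth actions. Our main result is that minimality removes every obstruction.

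\begin{thm}\label{smooth}
Every minimal action is a limit of smooth actions.
\end{thm}

We know of no earlier result of this kind for general minimal actions. Every action is conjugate to a bi-Lipschitz one \cite{dkn}. A $C^0$ foliation of a 3-manifold can be smoothed along the leaves \cite{calegari} and, in most cases, approximated by contact structures \cite{bowden,kr}; these methods do not yield transversely smooth foliations.

Recall the following facts, for which we refer to \cite{ghys01}. An action without finite orbit has a unique minimal set. If this set is not the circle, it is a Cantor set, called {\it exceptional}, and collapsing its gaps gives a minimal action. Two actions are {\it semi-conjugate} when they have the same bounded integral Euler class. This holds in particular if they have free orbits which are cyclically ordered in the same way. An action is semi-conjugate to a minimal one exactly when it maps onto it by a continuous monotone equivariant map of degree one. An action with a finite orbit is semi-conjugate to an action by rotations. Hence, by theorem \ref{smooth}, {\it the smooth actions have a dense image in the space of all semi-conjugacy classes.}

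The proof goes through three kinds of models. An action is {\it geometric} if there is an equivariant covering map $S^1\to\partial\Hyp$. It is {\it elementary} if it is conjugate to an action by rotations. In both cases it is conjugate to a smooth action; approximating the conjugacy by diffeomorphisms shows that it is a limit of smooth actions. Finally, we say that $\rho$ {\it has a handle} if some leaf of $\F_\rho$ contains a one-holed torus with trivial holonomy.

\begin{thm}\label{model}
Every minimal action which is not geometric is a limit of actions each of which is either elementary, or minimal with a handle.
\end{thm}

These models also apply to rigidity. An action is {\it locally rigid} if all nearby actions are semi-conjugate to it. It is {\it rigid} if its class is isolated in the space of semi-conjugacy classes; then every action in that class is locally rigid. Geometric actions are rigid, by S. Matsumoto \cite{matsumoto87} in the Fuchsian case and by K. Mann \cite{mann} in general. Conversely, K. Mann and M. Wolff proved that a rigid action is semi-conjugate to a geometric one \cite{mw}. They asked whether an action can be locally rigid without being rigid (\cite{mw}, Question 6.13). Here is the answer.

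\begin{thm}\label{rigid}
{\rm 1)} Every locally rigid minimal action is geometric.

{\rm 2)} For every $g\geq 2$, there exists a locally rigid action which is not rigid. It is not semi-conjugate to a geometric action, and it is not a limit of $C^2$ actions.
\end{thm}

Theorem \ref{model} is proved in sections \ref{bending} and \ref{shearing}: we first create a leaf with a non-cyclic fundamental group, and then handles in the neighboring leaves. In section \ref{smoothing} the handles absorb the error made in smoothing the generators, which gives theorem \ref{smooth}. The two parts of theorem \ref{rigid} are proved in sections \ref{local} and \ref{exceptional}. We do not determine all the non-minimal actions which are limits of smooth ones.

\section{The bending construction}\label{bending}

Two simple based loops which cross once, at the base point, give a {\it dual pair} $(a,b)$ when suitably oriented. That is, there is a presentation
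$$\pi=\Bigl\langle a,b,c_1,d_1,\dots,c_{g-1},d_{g-1}\ \Big\vert\ bab^{-1}a^{-1}=\prod_i[c_i,d_i]\Bigr\rangle .$$
If a homeomorphism $z$ commutes with $\rho(a)$, a new action is obtained by replacing $\rho(b)$ with $\rho(b)z$ and keeping the other generators. This is {\it bending along $a$}, which is also the main tool in \cite{mw}. One bends along $b$ in the same way. In the sequel, the trivial group counts as cyclic.

\begin{prop}\label{closing}
A minimal action which is not geometric is a limit of actions for which some point has a non-cyclic stabilizer.
\end{prop}

We begin with two lemmas.

\begin{lemme}\label{cover}
If $\rho$ is minimal, every continuous equivariant map $p:S^1\to\partial\Hyp$ is a covering.
\end{lemme}

\begin{proof}
Let $A\subset\partial\Hyp$ be an open arc with distinct end points. A {\it passage} over $A$ is a component of $p^{-1}(A)$ whose two ends are mapped to the two ends of $A$. Their number $N(A)$ is invariant under $\pi$. As $\Si$ is compact, the ends of $A$ can be moved by $\pi$ to a definite distance from each other. By the uniform continuity of $p$, the function $N$ is therefore bounded. It is not zero, since $p$ is not constant.

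Choose $A$ maximizing $N$ and a passage $J$ over $A$. If $p$ were not weakly monotone on $J$, some sub-arc of $A$ would have at least three passages in $J$ and at least one in every other passage over $A$, against maximality. So $p$ is weakly monotone on $J$ and on its translates, which cover $S^1$. The points near which $p$ is constant form a proper invariant open set, which must be empty. Thus $p$ is a local homeomorphism.
\end{proof}

\begin{lemme}\label{irrational}
Let $\rho$ be minimal. Assume that some non-separating simple loop $a$ has an irrational rotation number. Then $\rho$ is a limit of actions for which some point has a non-cyclic stabilizer.
\end{lemme}

\begin{proof}
We make a rotation number vary by bending, as is done in \cite{mw}. For $f\in{\rm Homeo}_+(S^1)$ define $Z(f)$ as follows. It is the set of periodic points if there are any; it is the minimal set of $f$ if this is a Cantor set; it is empty if $f$ is minimal. In each case there is a continuous flow $(z_t)$ which commutes with $f$, fixes $Z(f)$ pointwise, and moves all other points in the positive direction. Let $K_a$ be the minimal set of $\rho(a)$.

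We first reduce to the case where $K_a\not\subset Z(\rho(b))$ for some $b$ dual to $a$. Suppose that the inclusion holds for every dual $b$. If some $\rho(b)$ has periodic points, say of period $q$, then $K_a$ is fixed pointwise by $b^q$ and by $a^{-1}b^qa$. These elements have different axes, so $\rho$ itself has a non-cyclic stabilizer. Otherwise each $\rho(b)$ has a minimal Cantor set $K_b\supset K_a$. The group $\pi$ is generated by $a$ and its duals, and $\rho$ is minimal. Hence some $\rho(b)$ does not preserve $K_a$. Then $K_b\not\subset K_a=Z(\rho(a))$, and we exchange the roles of $a$ and $b$.

Now let $(z_t)$ be the flow associated with $\rho(b)$, put $f=\rho(a)$, and bend along $b$ by $\rho_t(a)=fz_t$. Choose $x\in K_a\smallsetminus Z(\rho(b))$ which is accumulated by $K_a$ from the left. Lift everything to $\R$. For any $t>0$ there are integers $n\geq 1$ and $m$ such that
$$z_t^{-1}(x)<f^n(x)-m<x .$$
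Thus the translation number of $f$ is less than $m/n$. On the other hand $(z_tf)^n(x)\geq z_tf^n(x)>x+m$, so the translation number of $fz_t$ is at least $m/n$.

By H\"older's theorem, a group acting freely on the circle is abelian. So some $u\neq 1$ in the free group $\langle c_1,d_1\rangle$ fixes a point $y$, and it does so for every $\rho_t$. Fix $t_0>0$. For $n$ large, $(fz_t)^n(y)$ varies by more than 1 when $t$ runs over $[0,t_0]$. Hence $\rho_t(a^n)$ fixes $y$ in $S^1$ for some $t\leq t_0$. The group $\langle u,a^n\rangle$ is not cyclic, since no non-zero power of $a$ is homologous to a power of $u$.
\end{proof}

\begin{proof}[Proof of proposition \ref{closing}]
We may assume that all stabilizers of $\rho$ are cyclic and, by lemma \ref{irrational}, that all non-separating simple loops have rational rotation numbers.

No $\ga\neq 1$ fixes an open interval $U$ pointwise. Indeed, if $x$ and $\rho(h)x$ were both in $U$, then $\ga$ and $h^{-1}\ga h$ would lie in a cyclic group, so $h$ would belong to the maximal cyclic subgroup containing $\ga$. The orbit of $x$ would then meet $U$ in a finite set. By Baire's theorem, some point $x_0$ has a trivial stabilizer.

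Let $E$ be a minimal set of the diagonal action on $S^1\times\partial\Hyp$. It projects onto $S^1$. If this projection were injective, $E$ would be the graph of a continuous equivariant map, and $\rho$ would be geometric by lemma \ref{cover}. So $E$ contains two points $(x,\xi)$ and $(x,\eta)$ with $\xi\neq\eta$.

Finitely many non-separating simple closed geodesics cut $\Si$ into disks. Infinitely many of their lifts cross the geodesic joining $\xi$ to $\eta$, and at most one of them is the axis of an element fixing $x$. Choose another one, $\ell$. Let $a$ generate its stabilizer and complete it to a dual pair $(a,b)$. Then $x$ is not periodic for $\rho(a)$; it is wandering, since the rotation number is rational. Given $\ep>0$, choose an open interval $J\ni x$ whose iterates under $\rho(a)$ are disjoint and of length less than $\ep$.

The group $\pi$ is an HNN extension of $F=\langle a,c_i,d_i\rangle$, with stable letter $b$. The translates of $\ell$ will be called {\it walls}. They are the edges of the Bass--Serre tree, and the complementary regions are its vertices. The regions adjacent to $\ell$ are $R$, whose stabilizer is $F$, and $b^{-1}R$. We say that $R$ is on the {\it left} of $\ell$ and $b^{-1}R$ on its {\it right}, and we extend this convention equivariantly. A wall is {\it active} if it can be written $\ga^{-1}\ell$ with $\rho(\ga)x_0\in J$.

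\smallskip
We claim: {\it there are four active walls, bounding disjoint half-planes, such that the complement of these half-planes is on the left of two of the walls and on the right of the two others.}

\smallskip
Choose $\xi_0$ with $(x_0,\xi_0)\in E$. Let $A$ be the open arc of $\partial\Hyp$ on the left of $\ell$. It contains $\xi$ or $\eta$, so $J\times A$ meets $E$. By minimality, $E$ is covered by finitely many sets $k^{-1}(J\times A)$. For every $h\in\pi$, one of these $k$ satisfies $kh\cdot(x_0,\xi_0)\in J\times A$. The wall $(kh)^{-1}\ell$ is then active, has $\xi_0$ on its left, and passes at a bounded distance from $h^{-1}o$, where $o\in\Hyp$ is an origin. Let $h^{-1}o$ tend to a point $\zeta\neq\xi_0$ of $\partial\Hyp$ which is not an end of a wall. As the family of walls is locally finite, our walls shrink to $\zeta$, together with the half-planes that they bound on the side opposite to $\xi_0$. The same argument applies with right instead of left. Taking four distinct points $\zeta$ proves the claim.

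Let $T$ be the finite subtree spanned by these four edges, with its four extreme vertices deleted. Write each vertex $v$ of $T$ as $\ga_v^{-1}R$ and put $x_v=\rho(\ga_v)x_0$. Write each edge $e$ of $T$, including the four terminal ones, as $\ga_e^{-1}\ell$ and put $y_e=\rho(\ga_e)x_0$; when $e$ is active we choose $\ga_e$ so that $y_e\in J$. The points $y_e$ are distinct, because the stabilizer of $x_0$ is trivial.

Let $\mathcal L$ (resp. $\mathcal R$) be the set of edges whose left (resp. right) vertex belongs to $T$. If $e\in\mathcal L$ has left vertex $v$, then $u_e=\ga_e\ga_v^{-1}$ lies in $F$ and sends $x_v$ to $y_e$. If $e\in\mathcal R$ has right vertex $v$, then $u'_e=b\ga_e\ga_v^{-1}$ lies in $F$ and sends $x_v$ to $\rho(b)y_e$.

The sets $\mathcal L$ and $\mathcal R$ have the same inactive edges and, by the claim, the same number of active edges. Let $\si:\mathcal L\to\mathcal R$ be the bijection which fixes the inactive edges and for which $y_e\mapsto y_{\si e}$ is increasing in $J$ on the active ones. There is a homeomorphism $z$, commuting with $\rho(a)$ and equal to the identity outside the iterates of $J$, such that $z(y_e)=y_{\si e}$ for all $e\in\mathcal L$. It moves points by less than $\ep$. Let $\rho'$ be obtained by bending along $a$ with $z$.

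Form a graph $G$ on the vertices of $T$ as follows. For each $e\in\mathcal L$, join the left vertex $v$ of $e$ to the right vertex $v'$ of $\si e$, and label this edge by
$$(u'_{\si e})^{-1}\,b\,u_e .$$
Under $\rho'$, this label sends $x_v$ to $x_{v'}$. So the labels define a homomorphism from $\pi_1(G,v)$ to the $\rho'$-stabilizer of $x_v$. It is injective by Britton's lemma. Indeed, for distinct edges $e$ and $\hat e$ we have $\ga_e\ga_{\hat e}^{-1}\notin\langle a\rangle$; hence
$$u_eu_{\hat e}^{-1}\notin\langle a\rangle,\qquad\text{resp.}\quad u'_e(u'_{\hat e})^{-1}\notin\langle bab^{-1}\rangle,$$
when they have the same left (resp. right) vertex, and a reduced path in $G$ spells a reduced word. Finally, $G$ has one more edge than it has vertices. One of its components has a free fundamental group of rank at least 2.
\end{proof}

Minimality may be lost in a perturbation. It is recovered as follows.

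\begin{lemme}\label{collapse}
Let $\rho_n$ converge to a minimal action $\rho$. There are actions $\rho'_n$ converging to $\rho$ with the following property. If $\rho_n$ has a finite orbit, $\rho'_n$ is elementary. If not, $\rho_n'$ is a minimal action obtained by collapsing the gaps, if any, of the minimal set of $\rho_n$.
\end{lemme}

\begin{proof}
For each $\ep>0$, a fixed finite subset of $\pi$ makes every $\rho$-orbit $\ep$-dense. Hence any minimal sets $\La_n$ of $\rho_n$ converge to $S^1$. When $\La_n$ is finite, let $\rho'_n$ agree with $\rho_n$ on $\La_n$ and be affine on the complementary arcs. Its image is finite, so it is elementary. When $\La_n$ is infinite, it is the support of a probability measure without atoms, and these measures can be chosen to converge to the Lebesgue measure. Their distribution functions $h_n$ tend uniformly to the identity. Define $\rho'_n$ by $\rho'_nh_n=h_n\rho_n$.
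\end{proof}

\section{The shearing construction}\label{shearing}

We need a version of bending which is not tied to a simple curve of $\Si$. Let $\la$ be an oriented 1-manifold without boundary and $J$ be an open interval. A {\it band} is an injective continuous map $\la\times J\to M_\rho$ which sends each component of $\la\times\{t\}$ into a leaf and each $\{u\}\times J$ into a fiber. We ask the projection of $\la$ to be locally injective and to run along the edges of a finite graph $\Gamma\subset\Si$.

Choose an increasing homeomorphism $z$ of $J$ for each component of $\la$. {\it Shearing} consists in cutting along the band and gluing back by $z$. More precisely, the band meets the fiber over a point of an edge of $\Gamma$ in finitely or countably many disjoint intervals. When a path in $\Si$ crosses the edge at this point, we insert in its holonomy the homeomorphism of the fiber which is $z^{\pm1}$ on each of these intervals, according to the sign of the crossing, and is the identity elsewhere. A small loop around a vertex of $\Gamma$ crosses each sheet of the band twice, with opposite signs. As the sheets are disjoint, its holonomy remains trivial. So we get a new action. It has the following two properties.
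\begin{itemize}
\item[(a)] When $J$ shrinks, the new action tends to $\rho$, whatever $z$ is. Indeed, the generators cross $\Gamma$ finitely many times, and only finitely many of the disjoint intervals in a fiber exceed a given length.
\item[(b)] If $\rho$ is minimal, every new leaf crosses the band, since otherwise it would be an old leaf. By sliding along the band, it crosses it over every point of some component of $\la$.
\end{itemize}

\begin{prop}\label{handle}
Let $\rho$ be a minimal non-elementary action for which some point has a non-cyclic stabilizer. Then $\rho$ is a limit of minimal actions with a handle.
\end{prop}

\begin{proof}
All curves will be piecewise geodesic.

{\it Spirals.} The foliation $\F_\rho$ has holonomy. Otherwise every homeomorphism in $\rho(\pi)$ would have an open fixed set, so $\rho(\pi)$ would act freely; by H\"older's theorem and minimality, $\rho$ would be elementary. Hence some simple closed curve in a leaf has non-trivial holonomy. Thicken it along the fibers into an embedded annulus. Inside, we find an annulus $A=\de\times\,]-r,0]$ such that $\de=\de\times\{0\}$ lies in a leaf and the other traces of leaves on $A$ spiral to $\de$. The fibers are oriented so that $A$ is on the negative side of $\de$.

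Notice that a compact subset of a leaf, together with a thin vertical thickening of it on the positive side, misses $\de\times\,]-r',0[$ for $r'$ small. This holds even if it meets $\de$.

\smallskip
{\it Two bands.} Let $L$ be a leaf whose fundamental group is not cyclic. It is not compact. If $L$ has positive genus, let $Y\subset L$ be a one-holed torus. If not, $L$ has at least three ends, and we let $Y$ be a pair of pants separating three of them. In both cases, each component $W$ of $L\smallsetminus Y$ is unbounded and is adjacent to one boundary circle of $Y$. Choose two disjoint proper arcs $\al_1,\al_2$ which cut $Y$ into a disk. Decrease $r$ so that $A\smallsetminus\de$ misses $Y$.

The limit set of $W$ in $M_\rho$ is closed, saturated and not empty. By minimality, $W\cap A$ is dense in $A$. Thus $W$ contains terminal rays of infinitely many distinct spirals; these rays are disjoint and properly embedded in $L$. Choose as many of them as there are end points of $\al_1\cup\al_2$ in $\partial W$. Take a disk in $\overline W$ which meets $\partial W$ in an arc containing these end points, and which touches each chosen ray only at its origin. Inside this disk, join the end points to the origins by disjoint arcs. In this way we obtain two disjoint lines $\la_1,\la_2\subset L$, with $\la_i\cap Y=\al_i$, which end in four distinct spirals. Their projection to $\Si$ is a finite graph.

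Choose a base point in $Y\smallsetminus(\al_1\cup\al_2)$ and a short vertical segment $\tau$ issuing from it on the positive side, with a coordinate $t\geq 0$. Let $\ga_1,\ga_2$ be the basis of $\pi_1(Y)$ dual to $\al_1,\al_2$. Transport $]0,\ep[\,\subset\tau$ along $\ga_i$ up to $\al_i$, and then along the whole of $\la_i$. For $\ep$ small this gives two disjoint bands. Indeed, the four tails are embedded and disjoint, because they occupy four small disjoint intervals in the circle which parametrizes the spirals. Their parts close to $\de$ miss the rest by the above remark, and what remains is the thickening of an embedded compact set. For the same reason, the bands meet a thin positive thickening of $Y$ only over $\al_1\cup\al_2$.

\smallskip
{\it The new holonomy.} Let $f_i$ be the holonomy of $\ga_i$ on $\tau$. After shearing the two bands by $z_1$ and $z_2$, it becomes $f'_i=f_iz_i$ on $]0,\ep[$. This is an arbitrary increasing homeomorphism from $]0,\ep[$ to $]0,f_i(\ep)[$. Choose $f'_1$ without fixed point. Then every point of $]0,\ep[$ tends to 0 under the iterates of $f'_1$ or of its inverse. Near $t=0$ there is a coordinate $s$, tending to $+\infty$ as $t\to0$, in which $f'_1(s)=s\pm1$. Choose $f'_2$ so that $f_2'(s)=2s$ for large $s$.

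By (a), the sheared action $\rho'$ tends to $\rho$ as $\ep\to0$. By (b), each of its leaves meets $]0,\ep[$, and hence meets $\tau$ at arbitrarily large values of $s$. In particular $\rho'$ has no finite orbit, and its minimal set $\La$ has points with $s$ arbitrarily large.

\smallskip
{\it The handle.} Let $\vp$ be the homomorphism from $\pi_1(Y)$ to the affine group of $\R$ which sends $\ga_1$ to $s\mapsto s\pm1$ and $\ga_2$ to $s\mapsto 2s$. Its image is solvable, torsion-free and not abelian. Its kernel is therefore not trivial; let $\widehat Y$ be the corresponding covering. We use Maskit's planarity theorem \cite{maskit}: {\it if a regular covering of an oriented surface of finite type is planar, its defining subgroup is normally generated by powers of simple loops.} An essential simple loop in $Y$ is conjugate to a member of a basis of $\pi_1(Y)$, or to the commutator of a basis. Its image under $\vp$ has infinite order. Hence $\widehat Y$ is not planar, and it contains a one-holed torus $K$.

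As $\La$ is perfect, we can choose $s\in\La$ arbitrarily large, which is neither an end of a gap nor a fixed point of a non-trivial element of the image of $\vp$. For such an $s$ large enough, the surface $K$ embeds in the leaf of $s$, with trivial holonomy. Collapsing the gaps is injective on this leaf and keeps the holonomy of $K$ trivial. Lemma \ref{collapse} concludes.
\end{proof}

Collapsing gaps can only enlarge stabilizers. So theorem \ref{model} follows from proposition \ref{closing}, lemma \ref{collapse} and proposition \ref{handle}.

\section{Smoothing of foliated bundles}\label{smoothing}

A compact subsurface $K$ of a leaf with trivial holonomy thickens into a {\it box} $K\times I\subset M_\rho$, where $I$ is a compact interval, each $K\times\{t\}$ lies in a leaf and each $\{k\}\times I$ in a fiber. The foliation of a box can be replaced by the suspension of a representation of $\pi_1(K)$. This operation, and its use for absorbing commutators, are classical; see \cite{thurston,gabai}, and \cite{lm}, where it is applied to open book foliations. We need the following form of the perfectness theorem \cite{bip,tsuboi}: {\it every compactly supported $C^\infty$ diffeomorphism of $\R$ is a product of two commutators of such diffeomorphisms.}

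\begin{prop}\label{absorb}
A minimal action with a handle is a limit of smooth actions.
\end{prop}

\begin{proof}
We choose successively a box, some bands, and the smooth approximations of the generators.

\smallskip
{\it The box.} By minimality, every leaf contains infinitely many disjoint plaques of the box around the handle, so it has infinite genus. By Baire's theorem, some point $x$ lies in the boundary of no fixed set ${\rm Fix}\,\rho(\ga)$. Its leaf has no holonomy. In this leaf choose a compact surface $K$ of genus 2 with connected boundary. Taking $K$ to be a thin neighborhood of a graph, we may assume that its projection misses a point $m\in\Si$.

Present $\Si$ as a $4g$-gon whose vertices are glued to $m$, and take the base point of $\Si$ inside the polygon, close to $m$. The side pairings $s$ generate $\pi$. The bundle $M_\rho$ is the product of the polygon with $S^1$, glued by the maps $\rho(s)$. The leaf of $x$ is tiled by copies of the polygon, one for each point of the orbit of $x$. Let $X$ be the finite set of those points whose tile meets $K$.

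For $y=\rho(\ga)x\in X$, the germ $\iota_y$ of $\rho(\ga)$ at $x$ does not depend on $\ga$. Let $I$ be a compact interval around $x$, so small that the intervals $I_y=\iota_y(I)$ are disjoint and that $\rho(s)\iota_y=\iota_{y'}$ on $I$ whenever $y$ and $y'=\rho(s)y$ are in $X$. These intervals define a box $B=K\times I$.

\smallskip
{\it The bands.} Identify the fiber over $m$ with $S^1$ by means of one corner of the polygon. In any leaf, the plaques of $B$ form a locally finite family of disjoint compact surfaces with connected boundaries. Removing them leaves the leaf connected. By minimality, each point over $m$ is therefore joined to $\partial K\times{\rm int}\,I$ by an embedded path in its leaf, which meets $B$ only at its end. We take the projection of this path in general position, leaving $m$ in the chosen corner and never returning to $m$.

By compactness, we get open intervals $V_1,\dots,V_k$ covering $S^1$ and arcs $u_1,\dots,u_k$ in $\Si$, in general position and leaving $m$ in this order, such that:
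\begin{itemize}
\item[$(*)$] transporting $\overline V_j$ along $u_j$ gives an embedded rectangle, which meets $B$ only in its last vertical side, and this side lies in $\partial K\times{\rm int}\,I$.
\end{itemize}
Different rectangles may cross each other. Condition $(*)$ involves finitely many strict inequalities between points of fibers. So it survives any $C^0$-small change of the holonomy which keeps the box $B$.

\smallskip
{\it The generators.} Approximate each $\iota_y$ by a diffeomorphism $\iota'_y:I\to I_y$. Then approximate each $\rho(s)$ by a diffeomorphism $\theta(s)$ which is equal to $\iota'_{y'}(\iota'_y)^{-1}$ on $I_y$ whenever $y$ and $y'=\rho(s)y$ are in $X$. Gluing by the maps $\theta(s)$ yields a smooth foliated bundle over $\Si\smallsetminus\{m\}$, in which $B$ is a smooth box. Its monodromy $\vp$ around $m$ is as $C^0$-close to the identity as we wish. By monotone interpolation we can write
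$$\vp^{-1}=z_k\cdots z_1,$$
where each $z_j$ is a diffeomorphism with compact support in $V_j$, again as $C^0$-close to the identity as we wish.

For $j=1,\dots,k$ in turn, transport $V_j$ along $u_j$ in the current foliation, extend this band slightly into $B$, and shear along it by $z_j$. If the approximations are close enough, $(*)$ holds at each step: the preceding shears are $C^0$-small, and they affect $B$ only near their own ends. Here the bands have end points, so shearing changes the monodromy at both of their ends. Around $m$ the monodromy becomes $\vp z_k\cdots z_1$, which is the identity; hence the foliation extends smoothly over $m$. The other ends are in the interior of $B$.

Thus we have a smooth foliation outside the interior of $B$. It is the product foliation near $K\times\partial I$, and its holonomy along $\partial K\times I$ is a diffeomorphism $\psi$ with compact support in ${\rm int}\,I$. As $\psi$ is a product of two commutators and $K$ has genus 2, there is a representation $\pi_1(K)\to{\rm Diff}^\infty_c({\rm int}\,I)$ with boundary value $\psi$. Fill $B$ with its suspension. The result is a smooth foliated circle bundle over $\Si$, that is, a smooth action $\rho'$.

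It remains to compare $\rho'$ with $\rho$. Represent the generators by fixed loops transverse to the projection of $\partial K$. Their preimage in $K$ consists of $N$ arcs, where $N$ does not depend on $I$. One obtains $\rho'(s)$ from $\theta(s)$ by composing it on both sides with the small shears, and with at most $N$ homeomorphisms each of which is supported in one of the intervals $I_y$. Choosing first $I$ small, and then $\theta$ close to $\rho$, makes $\rho'$ arbitrarily close to $\rho$.
\end{proof}

Since geometric and elementary actions are limits of smooth ones, theorem \ref{model} and proposition \ref{absorb} prove theorem \ref{smooth}.

\section{Local rigidity of minimal actions}\label{local}

Part 1) of theorem \ref{rigid} rests on the following fact.

\begin{prop}\label{flexible}
A minimal action with a handle is not locally rigid.
\end{prop}

\begin{proof}
Let $K\times I$ be a box around the handle. Choose a simple closed curve $c\subset K$ and a loop $\ga\subset K$ crossing it once. We may regard $I$ as an interval of $S^1$ fixed pointwise by $\rho(\ga)$. Let $J_n$ be open intervals shrinking to an interior point of $I$. Let $\rho_n$ be obtained by shearing along $c\times J_n$ by a homeomorphism of $J_n$ without fixed point. Then $\rho_n\to\rho$, and $\rho_n(\ga)$ preserves $J_n$ and moves all its points.

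Assume that $\rho$ is locally rigid. For large $n$ there is a continuous monotone map $h_n$ of degree one such that $h_n\rho_n=\rho h_n$. By property (b) of section \ref{shearing}, finitely many $\rho_n$-translates of $J_n$ cover the circle. So $h_n$ is not constant on $J_n$. It follows that $\rho(\ga)$ does not fix $h_n(J_n)$ pointwise: otherwise $h_n$ would be constant on the $\rho_n(\ga)$-orbits in $J_n$, hence on $J_n$.

A subsequence of the graphs of the $h_n$ converges to a monotone closed curve in $S^1\times S^1$, invariant under the diagonal action of $\rho$. The interiors of its maximal horizontal segments project to a proper invariant open subset of the circle, so there are no such segments. The same holds for vertical segments. Hence $h_n$ converges uniformly to a homeomorphism $h$ commuting with $\rho$. But $\rho(\ga)$ fixes $h(I)$ pointwise, and $h(I)$ contains $h_n(J_n)$ for large $n$. This is a contradiction.
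\end{proof}

\begin{proof}[Proof of theorem \ref{rigid}, part 1)]
Let $\rho$ be minimal and locally rigid. It is not elementary, since the angles of an action by rotations can be varied, and rotation numbers are invariant under semi-conjugacy. Being minimal, $\rho$ is not even semi-conjugate to an elementary action. So no nearby action is elementary. If $\rho$ were not geometric, theorem \ref{model} would give a nearby minimal action with a handle. Two semi-conjugate minimal actions are conjugate; hence $\rho$ would have a handle, against proposition \ref{flexible}.
\end{proof}

\section{Case of an exceptional minimal set}\label{exceptional}

We now prove part 2) of theorem \ref{rigid}. Two Schottky actions are combined along their boundary element, with orientations opposite to those which would give a Fuchsian group. The way we control the cyclic order is in the spirit of Matsumoto's basic partitions \cite{matsumoto16}.

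Cut $\Si$ along an essential separating simple closed curve into $\Si_1$ and $\Si_2$. Then $\pi=F_1*_{\langle c\rangle}F_2$, where $F_i$ is free and $c$ is the product of the commutators of a standard basis. A complete hyperbolic metric of finite area on the interior of $\Si_i$ gives a minimal action of $F_i$ on a circle $C_i$. There, $c$ has a unique fixed point $\infty_i$, whose stabilizer is $\langle c\rangle$. The points of its orbit are the {\it cusps}.

A hyperbolic metric with a funnel gives a Schottky action of $F_i$ on $S^1$, which maps to $C_i$ by collapsing each gap to a cusp. There are disjoint closed arcs $D_s$, where $s$ runs over the basis and its inverses, such that
$$s\,(S^1\smallsetminus{\rm int}\,D_{s^{-1}})\subset{\rm int}\,D_s. \leqno(**)$$
These inclusions are stable under $C^0$-small perturbations. They determine the cyclic order of the orbit of a point lying outside the arcs, and this orbit is free. Hence every action of $F_i$ satisfying $(**)$ has a continuous monotone equivariant map of degree one onto $C_i$.

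Let $G_i$ be the gap preserved by $c$ and $L_i=S^1\smallsetminus\overline G_i$. Reversing the orientations of $S^1$ and $C_i$ if necessary, we may assume that $c$ moves the points of $L_i$ in the positive direction. Precompose the letter of $c$ which acts first with a homeomorphism $\phi$ supported in $G_i$, near its attracting end. The induced action on $C_i$ is unchanged, and on $G_i$ the map $c$ becomes $c\phi$. We choose $\phi$ so small that $(**)$ still holds, and such that $c$ gets exactly two new fixed points, one attracting and one repelling.

Now $c$ has four fixed points. It moves two opposite arcs positively, one of them being $L_i$, and the two other arcs negatively. Conjugate the action of $F_2$, preserving the orientation, so that the two actions of $c$ coincide and $L_2$ is the arc opposite to $L_1$. This defines an action $\rho$ of $\pi$.

\begin{prop}\label{example}
Every action $\rho'$ close enough to $\rho$ is semi-conjugate to $\rho$. It has an exceptional minimal set, and some end point of a gap has an infinite cyclic stabilizer.
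\end{prop}

\begin{proof}
By $(**)$ there are monotone $F_i$-equivariant maps $h_i:S^1\to C_i$ for $\rho'$. The open arc $L'_i=h_i^{-1}(C_i\smallsetminus\{\infty_i\})$ is invariant under $\rho'(c)$ and contains no fixed point of it. So it is a component of $S^1\smallsetminus{\rm Fix}\,\rho'(c)$.

To locate it, fix an element $f_i\in F_i$ which is hyperbolic on $C_i$. Then $\rho'(f_i)$ has fixed points. They lie in $L'_i$, and they are close to the compact set ${\rm Fix}\,\rho(f_i)\subset L_i$. Hence $L'_i$ meets a fixed compact part of $L_i$, and $\rho'(c)$ moves it positively. On the other hand, $\rho'(c)$ still moves negatively the middle parts of the two arcs separating $L_1$ from $L_2$. Therefore {\it the closures of $L'_1$ and $L'_2$ are disjoint.}

Consider the Bass--Serre tree of the amalgam, with base edge $e_0$ joining $v_1$ to $v_2$. By equivariance, each vertex $v$ carries an oriented circle $C_v$, a copy of $C_1$ or $C_2$, whose cusps correspond to the edges at $v$. These circles, and the action of $\pi$ on their disjoint union, do not depend on $\rho'$. The maps $h_1,h_2$ extend to an equivariant family of monotone maps $h_v:S^1\to C_v$. Let $e$ be an edge with ends $v,v'$, and let $y\in S^1$. Since $L'_1$ and $L'_2$ are disjoint, if $h_v(y)$ is not the cusp $e$, then $h_{v'}(y)$ is the cusp $e$. By induction:
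\begin{itemize}
\item[$(\dagger)$] if $h_v(y)$ is not the cusp $e$, then for every vertex $w$ beyond $e$, the point $h_w(y)$ is the cusp of the edge which leads from $w$ towards $v$.
\end{itemize}

Fix a point $x_1\in C_1$ with trivial stabilizer in $F_1$, and choose $x\in h_1^{-1}(x_1)$. By $(\dagger)$, the point $h_v(\rho'(\ga)x)$ is $\ga x_1$ if $v=\ga v_1$, and is otherwise the cusp leading towards $\ga v_1$. It does not depend on $\rho'$. Given three distinct elements $\ga_1,\ga_2,\ga_3$, let $v$ be the median of the vertices $\ga_jv_1$. The three points $h_v(\rho'(\ga_j)x)$ are distinct, so their cyclic order is that of the points $\rho'(\ga_j)x$. Thus the orbit of $x$ is free and its cyclic order does not depend on $\rho'$. This proves that $\rho'$ is semi-conjugate to $\rho$.

The same description shows that the orbit of $x$ lies in $L'_1\cup L'_2$. Let $\La$ be a minimal set in its closure. As $F_1$ is minimal on $C_1$, we have $h_1(\La)=C_1$. Hence $\La$ is exceptional and meets $L'_1$. By iterating $c$, it contains the ends of $L'_1$, and these are ends of gaps. Let $y$ be one of them. We have $h_i(y)=\infty_i$ for $i=1,2$. By $(\dagger)$, every $h_v(y)$ is the cusp leading towards $e_0$. So the stabilizer of $y$ preserves $e_0$; it is equal to $\langle c\rangle$.
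\end{proof}

\begin{proof}[Proof of theorem \ref{rigid}, part 2)]
By proposition \ref{example}, $\rho$ is locally rigid. Let $\bar\rho$ be the minimal action obtained by collapsing its gaps. The two arcs which $c$ moves negatively are collapsed. So $\bar\rho(c)$ has exactly two fixed points and moves all other points in the positive direction. In a geometric action, a non-trivial element with a fixed point has an attracting one. Hence $\bar\rho$ is not geometric, and $\rho$ is not semi-conjugate to a geometric action. By part 1), $\bar\rho$ is not locally rigid. Therefore $\rho$ is not rigid.

Finally, we recall Duminy's theorem \cite{cc}: {\it in a $C^2$ codimension-one foliation of a closed manifold, a leaf of an exceptional minimal set which borders its complement has infinitely many ends.} By proposition \ref{example}, for every $\rho'$ close to $\rho$, one such leaf of $\F_{\rho'}$ is an annulus. So $\rho'$ is not of class $C^2$.
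\end{proof}

\begin{thebibliography}{99}

\bibitem{bowden} J. Bowden, {\it Approximating $C^0$-foliations by contact structures}, Geom. Funct. Anal. 26 (2016), 1255--1296.

\bibitem{bip} D. Burago, S. Ivanov, L. Polterovich, {\it Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008), 221--250.

\bibitem{calegari} D. Calegari, {\it Leafwise smoothing laminations}, Algebr. Geom. Topol. 1 (2001), 579--585.

\bibitem{cc} J. Cantwell, L. Conlon, {\it Endsets of exceptional leaves; a theorem of G. Duminy}, in Foliations: geometry and dynamics (Warsaw, 2000), World Scientific, 2002, 225--261.

\bibitem{dkn} B. Deroin, V. Kleptsyn, A. Navas, {\it Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire}, Acta Math. 199 (2007), 199--262.

\bibitem{gabai} D. Gabai, {\it Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983), 445--503.

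\bibitem{ghys93} \'E. Ghys, {\it Rigidit\'e diff\'erentiable des groupes fuchsiens}, Publ. Math. IH\'ES 78 (1993), 163--185.

\bibitem{ghys01} \'E. Ghys, {\it Groups acting on the circle}, Enseign. Math. 47 (2001), 329--407.

\bibitem{kr} W. Kazez, R. Roberts, {\it $C^0$ approximations of foliations}, Geom. Topol. 21 (2017), 3601--3657.

\bibitem{lm} F. Laudenbach, G. Meigniez, {\it Regularization of $\Gamma_1$-structures in dimension 3}, arXiv preprint, 2009.

\bibitem{mann} K. Mann, {\it Spaces of surface group representations}, Invent. Math. 201 (2015), 669--710.

\bibitem{mw} K. Mann, M. Wolff, {\it Rigidity and geometricity for surface group actions on the circle}, arXiv:1710.04902.

\bibitem{maskit} B. Maskit, {\it A theorem on planar covering surfaces with applications to 3-manifolds}, Ann. of Math. 81 (1965), 341--355.

\bibitem{matsumoto87} S. Matsumoto, {\it Some remarks on foliated $S^1$ bundles}, Invent. Math. 90 (1987), 343--358.

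\bibitem{matsumoto16} S. Matsumoto, {\it Basic partitions and combinations of group actions on the circle: a new approach to a theorem of Kathryn Mann}, Enseign. Math. 62 (2016), 15--47.

\bibitem{thurston} W. Thurston, {\it Existence of codimension-one foliations}, Ann. of Math. 104 (1976), 249--268.

\bibitem{tsuboi} T. Tsuboi, {\it On the uniform perfectness of diffeomorphism groups}, Adv. Stud. Pure Math. 52 (2008), 505--524.

\end{thebibliography}

\end{document}
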